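\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathsf{en}}
\newcommand{\UMD}{\operatorname{UMD}}
\newcommand{\BHT}{\operatorname{BHT}}
\newcommand{\sgn}{\operatorname{sgn}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\title[Uniform bounds for Banach-valued bilinear multipliers]{Uniform bounds for Banach-valued bilinear Hilbert transforms and monotone multipliers}
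\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bilinear Hilbert transforms are bounded uniformly in the slope on every triple of $q_j$-intermediate $\UMD$ spaces with $\sum 1/q_j>1$, paired by an arbitrary bounded trilinear form. One constant serves for all symbols that decrease in one frequency and increase in the other and, in the Banach range, for the indicators of all convex sets. For Hilbert spaces the exponents fill the range $1<p_1,p_2<\infty$, $p>2/3$, which is optimal for monotone symbols up to the endpoint. The proof dominates the trilinear form, in arbitrary Banach spaces, by the variational Carleson operators of its three arguments. It rests on a Christ--Kiselev decomposition that is rebalanced along a filtration.
\end{abstract}
\maketitle

\section{Introduction and main results}

Fix complex Banach spaces $\X_1,\X_2,\X_3$ and a trilinear form $\Pi:\X_1\times\X_2\times\X_3\to\mathbb C$ of norm at most one. A bounded measurable function $m$ on $\R^2$ defines the $\X_3'$-valued bilinear operator
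\[
T_m(f_1,f_2)(x)=\int_{\R^2}m(\xi_1,\xi_2)\,\Pi\big(\widehat f_1(\xi_1),\widehat f_2(\xi_2),\cdot\,\big)\,\e^{2\pi ix(\xi_1+\xi_2)}\dd\xi
\]
on functions $f_j\in\mathcal S(\R)\otimes\X_j$. The symbol $\pi i\sgn(\beta\xi_2-\xi_1)$ gives the bilinear Hilbert transform
\[
\BHT_\beta(f_1,f_2)(x)=\mathrm{p.v.}\int_\R\Pi\big(f_1(x-t),f_2(x+\beta t),\cdot\,\big)\frac{\mathrm dt}{t}.
\]
For scalar functions and fixed $\beta$, its $L^p$ bounds are due to Lacey and Thiele \cite{LT1,LT2}. Their constants blow up as $\beta$ tends to $0$ or $\infty$. Bounds independent of $\beta$ were the original goal, since Calder\'on's first commutator is an average of bilinear Hilbert transforms over the slope.

This article establishes such uniform bounds for Banach-valued functions. The singularity need not lie on a line. We call a symbol \emph{monotone} if
\begin{equation}\label{e:mono}
0\le m\le1,\qquad m\text{ is nonincreasing in }\xi_1\text{ and nondecreasing in }\xi_2.
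\end{equation}
Examples are the constant $1$, the indicators of the half-planes $\{\xi_1<\beta\xi_2\}$ with $\beta>0$, and the indicator of the region above any nondecreasing graph.

\subsection{Main results}
Let $2\le q<\infty$. Following Hyt\"onen and Lacey \cite{HL}, a space is \emph{$q$-intermediate} $\UMD$ if it is a complex interpolation space $[\mathcal Y,\mathcal H]_{2/q}$, where $\mathcal Y$ is $\UMD$ and $\mathcal H$ is a Hilbert space. See \cite{HNVW} for background.

\begin{thm}\label{t:main}
Let $\X_j$ be $q_j$-intermediate $\UMD$ for $j=1,2,3$. Let $1<p_1,p_2<\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$, and assume that
\begin{equation}\label{e:range}
\frac1{\max\{q_1,p_1'\}}+\frac1{\max\{q_2,p_2'\}}+\frac1{\max\{q_3,p\}}>1.
\end{equation}
Then for every monotone symbol $m$
\begin{equation}\label{e:main}
\|T_m(f_1,f_2)\|_{L^p(\R;\X_3')}\le C\|f_1\|_{L^{p_1}(\R;\X_1)}\|f_2\|_{L^{p_2}(\R;\X_2)},
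\end{equation}
where $C$ depends only on the spaces and the exponents. In particular, $\BHT_\beta$ satisfies this estimate uniformly in $0<\beta<\infty$.
\end{thm}

The range \eqref{e:range} is nonempty exactly when $\sum1/q_j>1$. If $\sum1/q_j<1$, even $\BHT_1$ can be unbounded for all exponents, see Example \ref{x:q}. For three Hilbert spaces, \eqref{e:range} reads $p>2/3$. Monotone symbols admit no uniform bound below $2/3$, see Example \ref{x:p}.

The geometry of the spaces enters through a single linear estimate. For an $\X$-valued trigonometric polynomial $f$ on $\T=\R/\Z$ and an interval $\omega\subset\R$, set
\[
P_\omega f(x)=\sum_{\xi\in\omega\cap\Z}\widehat f(\xi)\e^{2\pi i\xi x},\qquad
V_rf(x)=\sup\Big(\sum_i|P_{\omega_i}f(x)|_\X^r\Big)^{1/r},
\]
where the supremum is over finite families of disjoint intervals. We say that $\X$ has property $\mathsf V(r,p)$ if $\|V_rf\|_{L^p(\T)}\lesssim\|f\|_{L^p(\T;\X)}$, that is, if the variational Carleson theorem holds in $\X$ with these exponents.

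\begin{thm}\label{t:abs}
Let $1<p_1,p_2<\infty$, $\frac1p=\frac1{p_1}+\frac1{p_2}$ and $\max\{1,p\}<\sigma<\min\{p_1,p_2\}$. Suppose that $\X_1,\X_2,\X_3$ have the properties $\mathsf V(r_1,p_1)$, $\mathsf V(r_2,p_2)$, $\mathsf V(r_3,\sigma')$ respectively, where $1<r_j<\infty$ and $\sum1/r_j>1$. Then \eqref{e:main} holds uniformly over monotone symbols.
\end{thm}

The hypothesis of Theorem \ref{t:abs} is inherited by closed subspaces. Theorem \ref{t:main} therefore also holds for subspaces of intermediate spaces, whether or not $\Pi$ extends to the ambient triple.

When $p>1$, condition \eqref{e:range} is symmetric in the three spaces, and we may permute them. This gives the following consequence, which includes $\BHT_\beta$ for all real $\beta$.

\begin{cor}\label{c:convex}
Under the assumptions of Theorem \ref{t:main}, let also $p>1$. Then \eqref{e:main} holds for the indicator $m$ of every convex subset of $\R^2$, with a constant independent of the set.
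\end{cor}

For the duality pairing, the range can be written out explicitly.

\begin{cor}\label{c:dual}
Let $\X$ be $q$-intermediate $\UMD$ with $2\le q<4$, and let $\Pi(v,v',z)=zv'(v)$ on $\X\times\X'\times\mathbb C$. Then $T_m:L^{p_1}(\R;\X)\times L^{p_2}(\R;\X')\to L^p(\R)$, uniformly over monotone $m$, whenever
\[
\frac{2q}{q+2}<p_1,p_2<\infty,\qquad \frac23<p<\frac q{q-2}.
\]
\end{cor}

The study of the bilinear Hilbert transform on $\UMD$ spaces without lattice structure began with the Walsh model of Hyt\"onen, Lacey and Parissis \cite{HLP}. The Fourier case was settled under the condition $\sum1/q_j>1$ by Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV}, and independently by Amenta and Uraltsev \cite{AU}. Both papers work with a fixed slope. Uniform estimates, and the weakening of the intermediate assumption, are the two directions that \cite{DLMV} proposes for further work. Theorems \ref{t:main} and \ref{t:abs} address them. Uniformity also comes with more exponents: in the setting of Corollary \ref{c:dual}, the bounds of \cite{DLMV} require $p>2/(5-q)$.

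Uniform bounds for scalar functions were proved by Thiele \cite{Th}, Grafakos and Li \cite{GL1}, Li \cite{Li}, and Muscalu, Tao and Thiele \cite{MTT}. Uraltsev and Warchalski \cite{UW} reached the range $p>2/3$, and their theorem is the case of scalars and half-planes in Theorem \ref{t:main}. Scalar uniform bounds also follow from bounds for the triangular Hilbert transform \cite{KTZ}, which are now available at the symmetric point \cite{OAI}. That route is closed here, because the triangular Hilbert transform does not extend to general triples of Hilbert spaces, see Example \ref{x:tri}.

Curved singularities have been studied for scalar functions by Muscalu \cite{Mu}, by Grafakos and Li \cite{GL2} for the disc in the local $L^2$ range, and by Demeter and Gautam \cite{DG} for a lacunary polygon. Saari and Thiele \cite{ST} discuss the problem of general convex sets and prove partial results, which were extended by Ciccone \cite{Ci}.

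We do not treat the general smooth symbols of Coifman--Meyer type allowed in \cite{DLMV}, nor the case of equality in \eqref{e:range}. Outside Hilbert spaces, we make no claim that the dependence of \eqref{e:range} on $p_1,p_2$ is optimal.

\subsection{Techniques of proof and novelties}
Let $\Lambda_m$ be the trilinear form dual to $T_m$ on the circle. The core of the article is the inequality
\begin{equation}\label{e:young}
|\Lambda_m(f_1,f_2,f_3)|\lesssim\prod_{j=1}^3\|V_{r_j}f_j\|_{L^{p_j}(\T)},\qquad \sum_{j}\frac1{p_j}=1,\quad\sum_j\frac1{r_j}>1,
\end{equation}
for $1<p_j<\infty$, together with its stopped version, Proposition \ref{p:sew}. Both hold in arbitrary Banach spaces. One may view \eqref{e:young} as a trilinear form of Young's estimate for Stieltjes integrals \cite{Y}. The link between iterated Fourier integrals and rough integration also appears in the work of Do, Muscalu and Thiele \cite{DMT}.

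We parametrize the singular curve and attach to each frequency of $f_j$ a position $s_j$ on it. The form is a sum over $s_1<s_2$, and the relation $\xi_1+\xi_2+\xi_3=0$ forces $s_3$ to lie between $s_1$ and $s_2$. Repeated subdivision of the curve, as in the lemma of Christ and Kiselev \cite{CK}, writes the form as the integral of a sum of products of three partial Fourier sums. At a given point $x$, Young's choice of subdivision makes this sum converge absolutely. The difficulty is that this choice depends on $x$, while the identity holds only after integration in $x$.

The main novelty is to reveal $x$ one scale at a time and to rebalance the subdivision along the way. A rebalancing step affects only triples in which $s_3$ is not between $s_1$ and $s_2$. These oscillate, so their conditional expectation at scale $2^{-k}$ comes from arcs of extent about $2^k$ in $\xi_1$ or in $\xi_2$. On such an arc, the variation of $f_1$ or of $f_2$ is essentially constant at scale $2^{-k}$. The extent of the arc in the other direction plays no role, which explains the uniformity. Using conditional expectations to relax Young's condition is in the spirit of L\^e's stochastic sewing lemma \cite{Le}.

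Finally, the number of rebalancing steps is controlled by an energy built from the three variations. The rule that keeps the subdivision from branching too much is borrowed from balanced search trees \cite{BM}. Wave packets, trees and phase-space projections occur only inside the linear theorems that we quote in Subsection \ref{ss:var}.

\subsection*{Plan of the paper}
Section \ref{s:prelim} collects facts about variation operators and introduces the filtration. Section \ref{s:main} states the sewing estimate, derives the two theorems from it, and reduces it to three lemmata. These are proved in Sections \ref{s:prom}, \ref{s:term} and \ref{s:energy}. Section \ref{s:cor} contains the proofs of the corollaries and the examples.

\section{Variation operators and the filtration}\label{s:prelim}

\subsection{Notation}\label{ss:not}
We write $|\cdot|$ for the norm of any of the spaces, $\mathrm M$ for the Hardy--Littlewood maximal operator on $\T$, and $\mathrm M_tg=(\mathrm M|g|^t)^{1/t}$. For intervals, $L<L'$ means that every point of $L$ is smaller than every point of $L'$.

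The sewing estimate involves exponents $r_j,t_j\in(1,\infty)$ such that
\begin{equation}\label{e:exp}
\sum_{j=1}^3\frac1{r_j}>1,\qquad\frac1{t_1}+\frac1{t_3}<1,\qquad\frac1{t_2}+\frac1{t_3}<1.
\end{equation}
Given these, put $r=\max r_j$ and fix $0<\eps\le\frac1{2r}$ so that the first sum in \eqref{e:exp} is at least $1+\eps$ and the other two are at most $1-\eps$. Then
\begin{equation}\label{e:b}
b_i\coloneqq1+\eps-\frac1{r_i}\quad\text{satisfies}\quad0<b_i\le\min\Big\{1-\eps,\ \frac1{r_{3-i}}+\frac1{r_3}\Big\},\qquad i=1,2.
\end{equation}
Fix also integers $K\ge2r+5$ and $D\ge K/\eps+2$. In the proof of the sewing estimate, implicit constants depend on these parameters only.

\subsection{Variation operators}\label{ss:var}
For a bounded interval $\omega$, define $V_r(f;\omega)$ like $V_rf$, using only subintervals of $\omega$. Let $\phi(\mathrm D)$ denote the Fourier multiplier with symbol $\phi$. In this subsection $1<r<\infty$ is arbitrary.

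\begin{lem}\label{l:bv}
Let $f$ be a trigonometric polynomial with values in any Banach space. Then, pointwise,
\[
V_r(\phi(\mathrm D)f;\omega)\le\big(\sup_\omega|\phi|+\operatorname{Var}_\omega\phi\big)V_r(f;\omega).
\]
In particular,
\begin{equation}\label{e:harnack}
V_r(f;\omega)(x')\le\big(1+2\pi|\omega||x-x'|\big)V_r(f;\omega)(x),\qquad x,x'\in\R.
\end{equation}
\end{lem}

\begin{proof}
For an interval $\omega'\subset\omega$, summation by parts bounds $|P_{\omega'}\phi(\mathrm D)f(x)|$ by the constant in the statement times $\max|P_{\omega''}f(x)|$, the maximum being over intervals $\omega''\subset\omega'$. Apply this to each member of a disjoint family. For \eqref{e:harnack}, take $\phi(\xi)=\e^{2\pi i\xi(x'-x)}$.
\end{proof}

We use two known theorems.
\begin{itemize}
\item[(V)] The scalars have $\mathsf V(r,p)$ for $r>2$ and $r'<p<\infty$. This is due to Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.1]{OSTTW}.
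\item[(C)] If $\mathcal Y$ is $\UMD$ and $1<p<\infty$, then $\|\sup_\omega|P_\omega f|\|_{L^p(\T)}\lesssim\|f\|_{L^p(\T;\mathcal Y)}$. This is due to Hyt\"onen and Lacey \cite{HL} for intermediate spaces, and to Di Plinio \cite[Corollary A.1]{DP} in general.
\end{itemize}
Both are usually stated for symmetric partial sums. The versions above follow by modulating $f$ to have positive frequencies. Variational Carleson estimates in intermediate spaces were first obtained in \cite{AU2}. The range we need follows from (V) and (C) by interpolation.

\begin{lem}\label{l:int}
A $q$-intermediate $\UMD$ space has $\mathsf V(r,p)$ whenever $1<p<\infty$ and $\max\{q,p'\}<r<\infty$.
\end{lem}

\begin{proof}
Let first $f$ take values in a Hilbert space, and let $g$ be a standard Gaussian vector in the span of its coefficients. Since $|v|=c\,\E|\langle v,g\rangle|$ on that span, Minkowski's inequality gives $V_rf\le c\,\E V_r\langle f,g\rangle$. Thus (V) implies the case $q=2$.

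Now let $\X=[\mathcal Y,\mathcal H]_\vartheta$ with $\vartheta=2/q<1$, so that $\vartheta r>2$. As $1/p<1-1/r$, we can write $\frac1p=\frac{1-\vartheta}a+\frac\vartheta b$ with $1<a<\infty$ and $(\vartheta r)'<b<\infty$. Fix measurable maps $x\mapsto\omega_i(x)$, $i\le N$, each with finitely many values, which for each $x$ are disjoint bounded intervals. By (C) and the Hilbert case, the linear operator $f\mapsto(P_{\omega_i(x)}f(x))_{i\le N}$ maps
\[
L^a(\mathcal Y)\to L^a(\ell_N^\infty(\mathcal Y)),\qquad L^b(\mathcal H)\to L^b(\ell_N^{\vartheta r}(\mathcal H)),
\]
with bounds independent of $N$ and of the maps. By complex interpolation it maps $L^p(\X)$ to $L^p(\ell^r_N(\X))$. Given $f$, choose the intervals to attain $V_rf(x)$.
\end{proof}

\subsection{The filtration}\label{ss:filt}
Let $\Omega=[0,1)^D$ with Lebesgue measure. For $k\ge0$, let $\F_k$ be generated by the dyadic cubes of side $2^{-k}$, and let $\E_k$ be the conditional expectation. The variable $\mathsf x(y)=y_1+\dots+y_D$ is uniformly distributed modulo one. We regard every function $g$ on $\T$ as the random variable $g(\mathsf x)$, so that $\E g=\int_\T g$.

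On an atom of $\F_k$, the variable $\mathsf x$ ranges over an interval of length $D2^{-k}$. Its density there is a translate of $2^k\rho(2^k\cdot)$, where $\rho$ is the $D$-fold convolution of $\one_{[0,1]}$. Hence, for nonnegative $Y$ on $\Omega$ and nonnegative $g$ on $\T$,
\begin{equation}\label{e:reg}
\E_kY\le2^D\E_{k-1}Y,\qquad\E_kg\lesssim\mathrm Mg(\mathsf x).
\end{equation}
The reason for taking $D$ large is the following estimate for smooth $g$ on $\T$:
\begin{equation}\label{e:parts}
|\E_kg^{(K)}|\lesssim2^{kK}\big(\E_k|g|^{\frac1{1-\eps}}\big)^{1-\eps}.
\end{equation}
Indeed, $\rho$ is of class $C^{D-2}$, positive on $(0,D)$, symmetric about $D/2$, and a multiple of $x^{D-1}$ on $[0,1]$. So $\int_0^D|\rho^{(K)}/\rho|^{1/\eps}\rho<\infty$. Integration by parts and H\"older's inequality give \eqref{e:parts}.

\section{Proof of Theorems \ref{t:main} and \ref{t:abs}: sewing and energy estimates}\label{s:main}

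We first state the sewing estimate and deduce the theorems. We then construct the adapted subdivision and state the three lemmata from which the sewing estimate follows.

\subsection{The sewing estimate}
Let $f_j$ be nonzero $\X_j$-valued trigonometric polynomials, and let $m$ satisfy \eqref{e:mono} on $\Z^2$. Put
\[
\Lambda_m(f_1,f_2,f_3)=\sum_{\xi_1+\xi_2+\xi_3=0}m(\xi_1,\xi_2)\,\Pi\big(\widehat f_1(\xi_1),\widehat f_2(\xi_2),\widehat f_3(\xi_3)\big).
\]
The function $U_j=V_{r_j}f_j$ is bounded and everywhere positive. Let $A_{j,k}$ be the least integer power of two that is at least $\max_{0\le l\le k}(\E_lU_j^{t_j})^{1/t_j}$, and set
\[
H_k=A_{1,k}A_{2,k}A_{3,k},\qquad H_\infty=\sup_kH_k.
\]
These processes are adapted and do not depend on $m$. By \eqref{e:reg},
\begin{equation}\label{e:A}
A_{j,k-1}\le A_{j,k}\le2^DA_{j,k-1},\qquad A_{j,k}\le C_0\mathrm M_{t_j}U_j(\mathsf x).
\end{equation}

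\begin{prop}[sewing estimate]\label{p:sew}
Let $\X_j$ be arbitrary Banach spaces and assume \eqref{e:exp}. For every stopping time $\tau$ with values in $\{0,1,\dots,\infty\}$,
\[
|\Lambda_m(f_1,f_2,f_3)|\le C\,\E H_\tau+\mathsf{ERR},\qquad
\mathsf{ERR}\coloneqq\|\widehat f_1\|_{\ell^1}\|\widehat f_2\|_{\ell^1}\E\big[\one_{\{\tau<\infty\}}|f_3|\big],
\]
where $C$ depends only on the exponents $r_j,t_j$.
\end{prop}

Taking $\tau=\infty$ and $t_j$ slightly smaller than $p_j$ gives \eqref{e:young}. Finite stopping times serve to reach $p\le1$.

\begin{proof}[Proof of Theorem \ref{t:abs}]
Since $1/p_i+1/\sigma'<1$ for $i=1,2$, we can choose $t_1<p_1$, $t_2<p_2$ and $t_3<\sigma'$ so that \eqref{e:exp} holds. We first work on $\T$. Fix $f_1,f_2$, and let $T$ be the $\X_3'$-valued trigonometric polynomial with $\int_\T\langle T,f_3\rangle=\Lambda_m(f_1,f_2,f_3)$ for all $f_3$. Put
\[
F=C_0^2\,\mathrm M_{t_1}U_1\cdot\mathrm M_{t_2}U_2,\qquad\text{so that}\qquad\|F\|_p\lesssim\|f_1\|_{p_1}\|f_2\|_{p_2}.
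\]
We claim that for all $\lambda>0$
\begin{equation}\label{e:good}
\|\one_{\{F\le\lambda\}}T\|_{\sigma}\lesssim\|\min\{F,\lambda\}\|_\sigma.
\end{equation}
Let $\tau$ be the first $k$ with $A_{1,k}A_{2,k}>\lambda$. By \eqref{e:A}, $F(\mathsf x)>\lambda$ on $\{\tau<\infty\}$. As $\F_0$ is trivial, either $\tau=0$ everywhere, in which case $\{F\le\lambda\}$ is empty, or $\tau\ge1$ everywhere. In the second case \eqref{e:A} gives $H_\tau\lesssim\min\{F,\lambda\}\mathrm M_{t_3}U_3$. Proposition \ref{p:sew} and property $\mathsf V(r_3,\sigma')$ then yield
\[
\Big|\int_\T\langle T,f_3\rangle\Big|\le C\|\min\{F,\lambda\}\|_\sigma\|f_3\|_{\sigma'}+\|\widehat f_1\|_{\ell^1}\|\widehat f_2\|_{\ell^1}\int_{\{F>\lambda\}}|f_3|.
\]
By density this holds for all $f_3\in L^{\sigma'}(\T;\X_3)$. Taking $f_3$ supported in $\{F\le\lambda\}$ proves \eqref{e:good}. Consequently
\[
|\{|T|>\lambda\}|\lesssim|\{F>\lambda\}|+\lambda^{-\sigma}\int_\T\min\{F,\lambda\}^\sigma.
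\]
Integrating against $\lambda^{p-1}\dd\lambda$ and using $p<\sigma$, we obtain $\|T\|_p\lesssim\|F\|_p$. This is \eqref{e:main} on $\T$. By scaling it holds on $\R/R\Z$ for every $R>0$, with the same constant.

We pass to the line. A monotone symbol is locally Riemann integrable. Indeed, its oscillation on a grid square is the difference of its values at the upper left and lower right corners, and these differences telescope along antidiagonals. Let $f_j\in\mathcal S(\R)\otimes\X_j$ have compactly supported Fourier transforms. Apply the periodic estimate to
\[
f_j^R(x)=\sum_{n\in\Z}f_j(x+nR)=\frac1R\sum_{n\in\Z}\widehat f_j(n/R)\e^{2\pi inx/R}
\]
and to the restriction of $m$ to $(R^{-1}\Z)^2$. As $R\to\infty$, the outputs are Riemann sums converging pointwise to $T_m(f_1,f_2)$, and $\|f_j^R\|_{L^{p_j}(-R/2,R/2)}\to\|f_j\|_{p_j}$. Fatou's lemma gives \eqref{e:main}. A smooth frequency truncation and a second use of Fatou's lemma remove the support assumption.
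\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $r_j$ slightly larger than the three denominators in \eqref{e:range}, so that $\sum1/r_j>1$. Choose $\sigma$ with $\max\{1,p\}<\sigma<\min\{p_1,p_2,r_3\}$. Lemma \ref{l:int} verifies the hypotheses of Theorem \ref{t:abs}.
\end{proof}

\subsection{Positions, boxes and grids}
We begin the proof of Proposition \ref{p:sew}. Since $m=\int_0^1\one_{\{m>v\}}\dd v$, we may assume that $m$ takes only the values $0$ and $1$. Let all frequencies of the $f_j$ lie in $[-R,R]$, with $R$ an integer.

For an integer $|\xi|\le R$, let $\eta(\xi)$ be the least integer $\eta\in[-R,R]$ with $m(\xi,\eta)=1$, or $R+1$ if there is none. The function $\eta$ is nondecreasing. So there is an increasing homeomorphism $\gamma_2$ of $\R$ with $\eta(\xi)-1<\gamma_2(\xi)<\eta(\xi)$ for these $\xi$. Put $\gamma_1(s)=s$ and $\gamma_3=-\gamma_1-\gamma_2$. The \emph{position} of an integer $\xi_j\in[-R,R]$, regarded as a frequency of $f_j$, is $s_j=\gamma_j^{-1}(\xi_j)$. Then $m(\xi_1,\xi_2)=1$ if and only if $s_1<s_2$.

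For a function $\varphi$ of three positions, define the scalar trigonometric polynomial
\[
\mu(\varphi)(x)=\sum_{\xi_1,\xi_2,\xi_3}\varphi(s_1,s_2,s_3)\,\Pi\big(\widehat f_1(\xi_1),\widehat f_2(\xi_2),\widehat f_3(\xi_3)\big)\e^{2\pi i\Phi x},
\]
where
\begin{equation}\label{e:Phi}
\Phi=\xi_1+\xi_2+\xi_3=\big(\gamma_1(s_1)-\gamma_1(s_3)\big)+\big(\gamma_2(s_2)-\gamma_2(s_3)\big).
\end{equation}
If $\Phi=0$ and $s_1<s_2$, then $s_1<s_3<s_2$. Therefore
\begin{equation}\label{e:ext}
\E\mu(\varphi)=\Lambda_m(f_1,f_2,f_3)
\end{equation}
for every nonrandom $\varphi$ that vanishes on $\{s_1\ge s_2\}$ and equals one on $\{s_1<s_3<s_2\}$.

Fix a bounded open interval $I$ containing all positions. For an interval $J\subset I$, define its \emph{width} $d(J)$ and the local variations $u_j(J)$ by
\[
d(J)=\min\{|\gamma_1(J)|,|\gamma_2(J)|\},\qquad u_j(J)=V_{r_j}(f_j;\gamma_j(J)).
\]
A \emph{box} is a product $B=L_1\times L_2\times L_3$ of subintervals of $I$. We write $\mu(B)$ for $\mu(\one_B)$. This equals $\Pi$ applied to the three functions $P_{\gamma_j(L_j)}f_j$, so
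\begin{equation}\label{e:box}
|\mu(B)|\le u_1(L_1)u_2(L_2)u_3(L_3).
\end{equation}

The \emph{gaps} of a finite set $G\subset I$ are the components of $I\setminus G$. Choose a finite set $G_{-1}\subset I$ that contains no position and whose gaps have width at most one. For $k\ge0$, let $G_k$ be a minimal subset of $G_{k-1}$ whose gaps have width at most $2^k$. By minimality, two adjacent gaps of $G_k$ span an interval of width greater than $2^k$. Since $d$ is superadditive, for $l\ge0$ we get
\begin{equation}\label{e:gaps}
d(L)\le2^{k+l}\implies L\text{ meets at most }2^{l+1}+3\text{ gaps of }G_k.
\end{equation}
Fix $k_*\geq0$ with $G_{k_*}=\varnothing$, and put $\bar\tau=\min\{\tau,k_*\}$. Identities between functions of three positions are understood on $(I\setminus G_0)^3$.

\subsection{Height functions}
Fix $n_0\in\Z$ with $2^{n_0}\#G_0\le H_0$. A \emph{height function} is a map $h:G_0\to\{n_0,n_0+1,\dots\}$. By convention, the endpoints of $I$ have height $+\infty$. The \emph{$n$-cells} of $h$ are the gaps of $\{z\in G_0:h(z)\ge n\}$. Thus $h$ describes a subdivision of $I$ in which higher points are cut first.

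Let $\varphi_h$ be the indicator of the set of triples with $s_1<s_2$ such that every point of $G_0$ between $s_3$ and $[s_1,s_2]$ has height less than $\max_{(s_1,s_2)}h$. A maximum over an interval with no points of $G_0$ is $-\infty$. The condition on $s_3$ is void when $s_3\in[s_1,s_2]$, so \eqref{e:ext} applies to $\varphi_h$ for every fixed $h$.

Sorting the triples by the value of $\max_{(s_1,s_2)}h$ gives the Christ--Kiselev decomposition
\begin{equation}\label{e:CK}
\varphi_h=\sum_{J\text{ gap of }G_0}\one_{\{s\in J^3:\,s_1<s_2\}}+\sum_{n>n_0}\ \sum_{C\text{ $n$-cell}}\varphi_{n,C},\qquad
\varphi_{n,C}=\sum_{a<b}\one_{C_a\times C_b\times C_{[a,b]}}.
\end{equation}
Here $C_1<\dots<C_\nu$ are the $(n-1)$-cells in $C$, and $C_{[a,b]}$ is the convex hull of $C_a\cup C_b$. The term $\varphi_{n,C}$ collects the triples with $s_1,s_2\in C$ for which the maximum is $n-1$.

\subsection{Energy and the selection of heights}
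For an interval $J\subset I$, let
\[
\kappa(J)=\frac13\sum_{j=1}^3\Big(\frac{u_j(J)}{U_j}\Big)^{r_j},\qquad
w_k=1+\sum_{j=1}^3\Big(\frac{U_j}{A_{j,k}}\Big)^{t_j},\qquad
\en_k(J)=\E_k[w_k\kappa(J)].
\]
We call $\en_k(J)$ the \emph{energy} of $J$ at time $k$. It increases with $J$. For disjoint intervals $J_i$,
\begin{equation}\label{e:super}
\sum_i\kappa(J_i)\le1,\qquad\sum_i\en_k(J_i)\le\E_kw_k\le4.
\end{equation}
If $J\setminus G_0$ is covered by $N$ disjoint intervals $J_i$, then $u_j(J)\le\sum_iu_j(J_i)$, and hence
\begin{equation}\label{e:sub}
\en_k(J)\le N^r\max_i\en_k(J_i).
\end{equation}
Define the thresholds $\theta_{n,k}$ by
\[
H_k\theta_{n,k}^{1+\eps}=2^n.
\]
Since $w_k\le w_{k-1}$, the estimates \eqref{e:reg} and \eqref{e:A} imply
\begin{equation}\label{e:step}
\en_k(J)\lesssim\en_{k-1}(J),\qquad\theta_{n,k-1}\lesssim\theta_{n,k},\qquad k\ge1.
\end{equation}

We construct $\F_k$-measurable height functions $h_k$, starting from $h_{-1}\equiv n_0$. For $k\ge0$ and $n>n_0$, an \emph{$n$-piece at time $k$} is a nonempty intersection $P$ of an $n$-cell of $h_{k-1}$ with a gap of $G_k$. We call $P$
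\begin{itemize}
\item \emph{heavy} if $\en_k(P)>\theta_{n,k}$;
\item \emph{crowded} if it contains more than $16$ points with $h_{k-1}=n-1$;
\item \emph{selected} if it is heavy or crowded, and $h_{k-1}<n$ at one or both of its endpoints.
\end{itemize}
By \eqref{e:super}, no $n$-piece is selected when $n$ is large. Let $h_k$ be the least height function that satisfies $h_k\ge h_{k-1}$ and is at least $n$ at both endpoints of every selected $n$-piece, for all $n$.

An endpoint of an $n$-piece at which $h_{k-1}<n$ belongs to $G_k$. So
\begin{equation}\label{e:only}
h_k=h_{k-1}\quad\text{outside }G_k.
\end{equation}
In particular, the $n$-pieces at time $k$ are also the nonempty intersections of the $n$-cells of $h_k$ with the gaps of $G_k$.

A cell of $h_k$ is \emph{live} if it contains a point of $G_k$, and \emph{frozen} otherwise. By \eqref{e:only}, a frozen $n$-cell remains a frozen $n$-cell at all later times, and the heights inside it never change again.

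\begin{lem}\label{l:struct}
Let $n>n_0$ and $k\ge0$.
\begin{itemize}
\item[a.] An $n$-piece at time $k$ that lies in a live $n$-cell $C$ of $h_k$ is neither heavy nor crowded. Moreover, $\en_k(L)\lesssim2^{rl}\theta_{n,k}$ for every interval $L\subset C$ with $d(L)\le2^{k+l}$, $l\ge0$.
\item[b.] Every $n$-piece contains at most $118$ points of height $n-1$.
\item[c.] The selected $n$-pieces, taken over all times, are pairwise disjoint.
\end{itemize}
\end{lem}

\begin{proof}
a. Write the piece as $C\cap J$, where $J$ is a gap of $G_k$. Being live, $C$ contains an endpoint of $J$. This is an endpoint of the piece at which $h_{k-1}\le h_k<n$. If the piece were heavy or crowded, it would have been selected, and this endpoint would have been raised to height $n$. The second claim follows from \eqref{e:gaps} and \eqref{e:sub}.

b. We use induction on $k$. At time $0$, pieces contain no points of $G_0$. For $k\ge1$, write the piece as $C\cap J$ with $C$ an $n$-cell of $h_{k-1}$. If $C$ is frozen, the piece equals $C$ and was already a piece at time $k-1$. Suppose $C$ is live. By \eqref{e:gaps}, $J$ meets at most $7$ gaps of $G_{k-1}$. Part a.\ at time $k-1$ gives at most $7\cdot16+6=118$ points.

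c. An $n$-piece selected at time $k$ is a frozen $n$-cell of $h_k$. At each later time it is one of the $n$-pieces, and both its endpoints have height at least $n$. So it is not selected again, and it is disjoint from the $n$-pieces that are.
\end{proof}

\subsection{The three main lemmata}
Put
\[
N_n=\#\{z\in G_0:h_{\bar\tau}(z)\ge n\},\qquad\Sigma=\sum_{n\ge n_0}2^nN_n.
\]
The first lemma bounds the cost of changing the subdivision.

\begin{lem}[promotion lemma]\label{l:prom}
Pointwise on $\Omega$,
\[
\sum_{1\le k\le\bar\tau}\big|\E_k\mu(\varphi_{h_k}-\varphi_{h_{k-1}})\big|\lesssim\Sigma.
\]
\end{lem}

The second bounds the sum \eqref{e:CK} for the final subdivision.

\begin{lem}[terminal lemma]\label{l:term}
We have $|\E\mu(\varphi_{h_{\bar\tau}})|\le C\,\E[\Sigma+H_{\bar\tau}]+\mathsf{ERR}$.
\end{lem}

The third counts the points that have been raised.

\begin{lem}[energy lemma]\label{l:energy}
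We have $\E\Sigma\lesssim\E H_{\bar\tau}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:sew}]
The function $h_0$ is nonrandom, so \eqref{e:ext} applies to $\varphi_{h_0}$. Telescoping gives
\[
\Lambda_m(f_1,f_2,f_3)=\E\mu(\varphi_{h_{\bar\tau}})-\sum_{k\ge1}\E\big[\one_{\{k\le\bar\tau\}}\E_k\mu(\varphi_{h_k}-\varphi_{h_{k-1}})\big].
\]
Apply the three lemmata and use $H_{\bar\tau}\le H_\tau$.
\end{proof}

\section{Box estimates and the proof of the promotion lemma}\label{s:prom}

In this section we work on a fixed atom of $\F_k$. There the energies $\en_k$, the thresholds $\theta_{n,k}$ and the functions $h_{k-1},h_k$ are nonrandom.

\subsection{Two estimates for boxes}
The first estimate is the only place where $\sum1/r_j>1$ is used. The exponents on its right hand side add up to $1+\eps$.

\begin{lem}\label{l:thin}
Let $i\in\{1,2\}$ and $l\ge0$. Let $L_1,L_2,L_3$ be subintervals of an interval $L\subset I$, with $|\gamma_i(L_i)|\le2^{k+l+1}$. Then
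\[
\Big(\E_k\big[u_1(L_1)u_2(L_2)u_3(L_3)\big]^{\frac1{1-\eps}}\Big)^{1-\eps}\lesssim2^lH_k\,\en_k(L_i)^{1/r_i}\,\en_k(L)^{b_i}.
\]
In particular,
\begin{equation}\label{e:thin}
d(L)\le2^k\implies\E_k\big[u_1(L)u_2(L)u_3(L)\big]\lesssim H_k\,\en_k(L)^{1+\eps}.
\end{equation}
\end{lem}

\begin{proof}
We take $i=1$, the other case being identical. Since $w_k\ge1$ and $\E_kw_k\le4$, Chebyshev's inequality provides a point of the atom at which $w_k\le12$ and $\kappa(L_1)\le3\,\en_k(L_1)$. At that point
\[
u_1(L_1)\le U_1(3\kappa(L_1))^{1/r_1}\lesssim A_{1,k}\,\en_k(L_1)^{1/r_1}.
\]
On the atom, $\mathsf x$ varies by at most $D2^{-k}$. By \eqref{e:harnack}, the bound for $u_1(L_1)$ therefore holds on the whole atom, with an extra factor $2^l$.

For the other two factors, we use $\kappa\le1\le w_k$, the choice of $\eps$, and \eqref{e:b}:
\[
u_2(L_2)u_3(L_3)\lesssim A_{2,k}A_{3,k}\,w_k^{\frac1{t_2}+\frac1{t_3}}\kappa(L)^{\frac1{r_2}+\frac1{r_3}}\le A_{2,k}A_{3,k}\,w_k^{1-\eps}\kappa(L)^{b_1}.
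\]
Since $b_1\le1-\eps$, H\"older's inequality gives $\E_k[w_k\kappa(L)^{b_1/(1-\eps)}]\le4\,\en_k(L)^{b_1/(1-\eps)}$. Multiplying the two bounds completes the proof.
\end{proof}

A box $L_1\times L_2\times L_3$ is \emph{separated of type $1$} if $L_1<L_2<L_3$, and \emph{separated of type $2$} if $L_3<L_1<L_2$. A \emph{pivot} for such a box is a point $z\in I$ lying weakly to the right of its leftmost side and weakly to the left of its rightmost side. For $i=1,2$ and $l\ge0$, set
\[
Z_l^i(z)=\{s\in I:|\gamma_i(s)-\gamma_i(z)|<2^{k+l}\}.
\]
This is an interval of width at most $2^{k+l+1}$.

\begin{lem}\label{l:sep}
Let $B=L_1\times L_2\times L_3\subset L^3$ be separated of type $i$ with pivot $z$, where $L\subset I$ is an interval. Write $Z_l=Z_l^i(z)$. Then
\[
|\E_k\mu(B)|\lesssim H_k\sum_{\substack{l\ge0\\B\cap Z_l^3\ne\varnothing}}2^{(1-K)l}\,\en_k(L_i\cap Z_l)^{1/r_i}\,\en_k(L\cap Z_l)^{b_i},
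\]
where $Z_l^3$ denotes the cube $Z_l\times Z_l\times Z_l$.
\end{lem}

\begin{proof}
The box $B\cap Z_0^3$ is handled by \eqref{e:box} and Lemma \ref{l:thin}. For $l\ge1$, the set $B\cap(Z_l^3\setminus Z_{l-1}^3)$ is a disjoint union of at most $26$ boxes. Let $B'=L_1'\times L_2'\times L_3'$ be one of them, and assume that it contains a triple of positions.

On $B$ the two differences in \eqref{e:Phi} have a common fixed sign $\varsigma\in\{\pm1\}$. The $i$-th difference involves the two extreme points of the triple, and both $z$ and the remaining point lie between them. Hence, on $B'$,
\[
\varsigma\Phi\ge\max_j|\gamma_i(s_j)-\gamma_i(z)|\ge2^{k+l-1}.
\]
Let $a_j$ be the minimum of $\varsigma\xi_j$ over the integers $\xi_j\in[-R,R]$ with position in $L_j'$. Since $B'$ is a product set, $a\coloneqq a_1+a_2+a_3\ge2^{k+l-1}$.

We have $\mu(B')=g^{(K)}$ with $g=\mu\big((2\pi\sqrt{-1}\,\Phi)^{-K}\one_{B'}\big)$. On $B'$,
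\[
|\Phi|^{-K}=\frac1{(K-1)!}\int_0^\infty v^{K-1}\e^{-av}\prod_{j=1}^3\min\big\{1,\e^{-v(\varsigma\xi_j-a_j)}\big\}\dd v.
\]
Each factor in the product is a monotone function of one frequency with values in $[0,1]$. Lemma \ref{l:bv} therefore gives the pointwise bound
\[
|g|\le8a^{-K}u_1(L_1')u_2(L_2')u_3(L_3').
\]
Now apply \eqref{e:parts}, and then Lemma \ref{l:thin} with $L\cap Z_l$ in place of $L$.
\end{proof}

\subsection{A single promotion}

\begin{lem}\label{l:rot}
Let $h'$ be obtained from a height function $h$ by raising one point $z$ from height $n$ to height $n+1$. Let $C$ be the $(n+2)$-cell containing $z$. Then
\[
\varphi_{h'}-\varphi_h=\sum_Bc_B\one_B,\qquad c_B\in\{0,1,-1\},
\]
where $B$ runs over the separated boxes with pivot $z$ whose sides are $n$-cells contained in $C$.
\end{lem}

\begin{proof}
Suppose $\varphi_h(s)\ne\varphi_{h'}(s)$. Then $s_1<s_2$ and $s_3\notin[s_1,s_2]$. Let $J=(s_1,s_2)$, and let $J'$ be the open interval between $s_3$ and $[s_1,s_2]$. Necessarily $z\in J\cup J'$. Thus $\varphi_h(s)=1$ exactly when $\max_{J'}h<\max_Jh$, and likewise for $h'$.

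For this comparison to change, one maximum must pass from $n$ to $n+1$, and the other must equal $n$ or $n+1$. So each of $J,J'$ contains a point of height at least $n$, and neither contains a point of height at least $n+2$. This says that $s$ lies in one of the boxes described.

These boxes are pairwise disjoint. On each of them, both maxima are attained at points of height at least $n$, so they are constant. Hence $\varphi_h$ and $\varphi_{h'}$ are constant on each box.
\end{proof}

\subsection{Proof of Lemma \ref{l:prom}}
Let $k\ge1$. We pass from $h_{k-1}$ to $h_k$ by raising one point of $G_k$ by one unit at a time. Consider one such step $h\to h'$, with $z,n,C$ as in Lemma \ref{l:rot}. We claim that
\begin{equation}\label{e:one}
|\E_k\mu(\varphi_{h'}-\varphi_h)|\lesssim2^n.
\end{equation}

Since $h\ge h_{k-1}$, the cell $C$ lies in an $(n+2)$-cell $C^*$ of $h_{k-1}$. This cell is live, because it contains $z\in G_k\subset G_{k-1}$. Fix $i\in\{1,2\}$ and $l\ge0$, and write $Z_l=Z_l^i(z)$. By \eqref{e:step} and Lemma \ref{l:struct}a.\ at time $k-1$,
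\[
\en_k(C\cap Z_l)\lesssim\en_{k-1}(C\cap Z_l)\lesssim2^{rl}\theta_{n+2,k-1}\lesssim2^{rl}\theta_{n,k}.
\]

Next we count boxes. By \eqref{e:gaps}, $C\cap Z_l$ meets $O(2^l)$ gaps $J$ of $G_k$. Inside each of them $h=h_{k-1}$, and $C^*\cap J$ is an $(n+2)$-piece at time $k$. By Lemma \ref{l:struct}b., the points of height $n+1$ cut it into at most $119$ $(n+1)$-pieces, each containing at most $118$ points of height $n$. So $O(2^l)$ $n$-cells of $h$ meet $C\cap Z_l$, and $O(2^{3l})$ of the boxes in Lemma \ref{l:rot} meet $Z_l^3$.

Lemma \ref{l:sep} with $L=C$ now bounds the left hand side of \eqref{e:one} by a constant times
\[
H_k\sum_{l\ge0}2^{3l}2^{(1-K)l}\big(2^{rl}\theta_{n,k}\big)^{1+\eps}\lesssim H_k\theta_{n,k}^{1+\eps}=2^n,
\]
where we used $K\ge2r+5$. This proves \eqref{e:one}.

Up to time $\bar\tau$, there are at most $N_{n+1}$ steps from height $n$ to height $n+1$. Summing \eqref{e:one} over all steps proves the lemma. \qed

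\section{Proof of Lemma \ref{l:term}}\label{s:term}

We use \eqref{e:CK} with $h=h_{\bar\tau}$ and treat the gaps of $G_0$, the frozen cells and the live cells separately.

\subsection{The gaps of $G_0$}
Let $J$ be a gap of $G_0$. One of the open intervals $\gamma_1(J),\gamma_2(J)$ has length at most one, and so contains at most one integer. Thus $\{s\in J^3:s_1<s_2\}$ contains the same triples of positions as some box in $J^3$. By \eqref{e:box}, \eqref{e:thin} and \eqref{e:super}, these terms contribute at most a constant times
\[
H_0\sum_J\en_0(J)^{1+\eps}\lesssim H_0.
\]

\subsection{The frozen cells}
Let $C$ be a frozen $n$-cell of $h_{\bar\tau}$ with $\varphi_{n,C}\ne0$. It contains a point of height $n-1$, so there are at most $N_{n-1}$ such cells. Let $k\le\bar\tau$ be the first time at which $C$ is a frozen $n$-cell. We have $k\ge1$, because $C$ meets $G_0$.

The cell $C$ is an $n$-piece at time $k$. So $d(C)\le2^k$, and by Lemma \ref{l:struct}b.\ the sum $\varphi_{n,C}$ consists of $O(1)$ boxes. Hence
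\[
|\mu(\varphi_{n,C})|\lesssim W(C)\coloneqq u_1(C)u_2(C)u_3(C).
\]
The $n$-cell of $h_{k-1}$ containing $C$ is live, since otherwise it would be frozen and equal to $C$. Lemma \ref{l:struct}a.\ and \eqref{e:step} give $\en_k(C)\lesssim\theta_{n,k}$. By \eqref{e:thin}, $\E_kW(C)\lesssim2^n$.

For fixed $n,k$ and a fixed interval $C$, consider the event that $k\le\bar\tau$, that $C$ first becomes a frozen $n$-cell at time $k$, and that it then contains a point of height $n-1$. This event belongs to $\F_k$. On it we may replace $W(C)$ by $\E_kW(C)$ under the expectation. The frozen cells therefore contribute at most a constant times $\sum_{n>n_0}2^n\E N_{n-1}=2\E\Sigma$.

\subsection{The live cells}
Live cells exist only if $\bar\tau<k_*$, and then $\tau<\infty$. Work on an atom of $\F_k$ contained in $\{\bar\tau=k\}$. Let $C$ be a live $n$-cell, and let $C_a^-$ and $C_a^+$ be the parts of $I$ to the left and to the right of $C_a$. Then
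\begin{equation}\label{e:live}
\varphi_{n,C}=\sum_{a<b}\one_{C_a\times C_b\times I}-\sum_{b=2}^{\nu}\one_{C_{[1,b-1]}\times C_b\times C_b^+}-\sum_{a=1}^{\nu-1}\one_{C_a\times C_{[a+1,\nu]}\times C_a^-}.
\end{equation}

The rectangles $C_a\times C_b$ are pairwise disjoint as $n,C,a,b$ vary. In the first sum of \eqref{e:live}, the third argument of $\Pi$ is $f_3$ itself. So all the first sums together contribute at most $\|\widehat f_1\|_{\ell^1}\|\widehat f_2\|_{\ell^1}|f_3|$ pointwise, and at most $\mathsf{ERR}$ in expectation.

Discard the empty boxes in the other two sums. Those in the second sum are separated of type $1$, with pivot $\sup C_b$. Those in the third are separated of type $2$, with pivot $\inf C_a$. In both cases the first two sides lie in $C$. Fix $n$ and a type $i$, and let $\mathcal Z$ be the set of pivots that arise from all live $n$-cells. Different boxes have different pivots, and $\#\mathcal Z\le N_{n-1}$.

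A gap of $G_k$ meets at most two live $n$-cells, since each of them contains one of its endpoints. The points of $\mathcal Z$ have height at least $n-1$ and lie in the closures of live $n$-cells. By Lemma \ref{l:struct}a., the closure of a gap thus contains $O(1)$ points of $\mathcal Z$.

Now $s\in Z_l^i(z)$ if and only if $z\in Z_l^i(s)$. So \eqref{e:gaps} shows that the intervals $Z_l^i(z)$, $z\in\mathcal Z$, have overlap $O(2^l)$. Colouring them greedily from left to right splits them into $O(2^l)$ disjoint families. By H\"older's inequality and \eqref{e:super},
\[
\sum_{z\in\mathcal Z}\en_k(Z_l^i(z))^{b_i}\le N_{n-1}^{1-b_i}\Big(\sum_{z\in\mathcal Z}\en_k(Z_l^i(z))\Big)^{b_i}\lesssim2^lN_{n-1}^{1-b_i}.
\]

Apply Lemma \ref{l:sep} with $L=I$. Since $L_i$ lies in a live $n$-cell, Lemma \ref{l:struct}a.\ gives $\en_k(L_i\cap Z_l^i(z))\lesssim2^{rl}\theta$, where $\theta=\theta_{n,k}$. The sum over $l$ converges by the choice of $K$. As $1-b_i=1/r_i-\eps$, the boxes with these $n$ and $i$ satisfy
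\[
\sum_B|\E_k\mu(B)|\lesssim H_k\theta^{1/r_i}N_{n-1}^{1-b_i}=H_k\theta^\eps(\theta N_{n-1})^{1-b_i}\le2^nN_{n-1}+H_k\theta^\eps\one_{\{\theta<1\}}.
\]
For the last inequality, distinguish the cases $\theta N_{n-1}\ge1$ and $\theta N_{n-1}<1$. In the latter, either $N_{n-1}=0$ or $\theta<1$. Since $\theta_{n,k}$ is geometric in $n$, summing over $n$ and $i$ gives $O(\Sigma+H_k)$. Taking expectations completes the proof. \qed

\section{Proof of Lemma \ref{l:energy}}\label{s:energy}

For $n>n_0$, let $Y_n$ be the number of heavy $n$-pieces selected at times $k\le\bar\tau$. By Lemma \ref{l:struct}c., at most $N_{n-1}/16$ crowded $n$-pieces are selected in the same period. Every point with $h_{\bar\tau}=n$ is an endpoint of a selected $n$-piece. Therefore
\[
N_n\le N_{n+1}+2Y_n+\tfrac18N_{n-1},\qquad n>n_0.
\]
Multiply by $2^n$ and sum. The choice of $n_0$ gives
\[
\Sigma\le H_0+\tfrac12\Sigma+2\sum_{n>n_0}2^nY_n+\tfrac14\Sigma.
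\]
Since $\Sigma$ is finite, it suffices to prove
\begin{equation}\label{e:heavy}
\sum_{n>n_0}2^n\E Y_n\lesssim\E H_{\bar\tau}.
\end{equation}

We sort the times by the value of $A_k=(A_{1,k},A_{2,k},A_{3,k})$. For a triple $\alpha$ of integer powers of two, put
\[
H^\alpha=\alpha_1\alpha_2\alpha_3,\qquad w^\alpha=1+\sum_j(U_j/\alpha_j)^{t_j},\qquad\theta_n^\alpha=(2^n/H^\alpha)^{1/(1+\eps)}.
\]
Let $\Omega_\alpha$ be the event that $A_k=\alpha$ for some $k\le\bar\tau$. Conditioning at the first such $k$, at which $w_k=w^\alpha$, we obtain
\[
\E[w^\alpha\one_{\Omega_\alpha}]\le4|\Omega_\alpha|.
\]

Let $Y_n^\alpha$ count the heavy $n$-pieces selected at times $k\le\bar\tau$ with $A_k=\alpha$. Each of them satisfies $\theta_n^\alpha<\E_k[w^\alpha\kappa(P)]$. The event that a given interval $P$ is counted at time $k$ belongs to $\F_k$. Using Lemma \ref{l:struct}c.\ and \eqref{e:super}, we get
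\[
\theta_n^\alpha\,\E Y_n^\alpha\le\E\Big[w^\alpha\sum_{P\text{ counted in }Y_n^\alpha}\kappa(P)\Big]\le\E[w^\alpha\one_{\Omega_\alpha}]\le4|\Omega_\alpha|.
\]
Also $Y_n^\alpha=0$ unless $\theta_n^\alpha<4$. Hence
\[
\sum_n2^n\E Y_n^\alpha\le4H^\alpha|\Omega_\alpha|\sum_{n:\,\theta_n^\alpha<4}(\theta_n^\alpha)^\eps\lesssim H^\alpha|\Omega_\alpha|.
\]
Each time $A_k$ changes, $H_k$ at least doubles. So $\sum_\alpha H^\alpha\one_{\Omega_\alpha}\le2H_{\bar\tau}$, and summing over $\alpha$ proves \eqref{e:heavy}. \qed

This completes the proofs of Proposition \ref{p:sew} and of Theorems \ref{t:main} and \ref{t:abs}.

\section{Proof of the corollaries, and examples}\label{s:cor}

\subsection{Proof of Corollary \ref{c:convex}}
Put $p_3=p'$ and $\xi_3=-\xi_1-\xi_2$. Condition \eqref{e:range} becomes $\sum_j1/\max\{q_j,p_j'\}>1$, which is invariant under permutations. By duality, Theorem \ref{t:main} therefore covers every symbol that is monotone as a function of some ordered pair among $\xi_1,\xi_2,\xi_3$.

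A convex set of positive measure is, up to a null set, an increasing union of bounded convex polygons. By dominated convergence and Fatou's lemma it suffices to treat such a polygon. Its indicator agrees almost everywhere with
\[
\one_\omega(\xi_1)\big(\one_{\{\xi_2>\psi_-(\xi_1)\}}-\one_{\{\xi_2>\psi_+(\xi_1)\}}\big),
\]
where $\omega$ is an interval and the $\psi_\pm$ are piecewise linear with monotone slopes. We may thus write it as a signed sum of at most six symbols $\one_{\omega'}(\xi_1)\one_{\{\xi_2>\psi(\xi_1)\}}$. Here $\omega'$ is an interval, and $\psi$ is a continuous piecewise linear function on $\R$ whose slopes all lie in one of $[0,\infty)$, $[-1,0]$, $(-\infty,-1]$.

In these three cases, $\one_{\{\xi_2>\psi(\xi_1)\}}$ is monotone as a function of $(\xi_1,\xi_2)$, of $(\xi_3,\xi_2)$ and of $(\xi_3,\xi_1)$, respectively. For the last two, write the condition as
\[
\xi_2-\psi(-\xi_2-\xi_3)>0\qquad\text{and}\qquad-\xi_3-\xi_1-\psi(\xi_1)>0.
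\]
The factors $\one_{\omega'}(\xi_1)$ are uniformly bounded multipliers on $L^{p_1}(\R;\X_1)$, because $\X_1$ is $\UMD$. \qed

\subsection{Proof of Corollary \ref{c:dual}}
The dual $\X'$ is again $q$-intermediate, so Theorem \ref{t:main} applies with $(q_1,q_2,q_3)=(q,q,2)$. Condition \eqref{e:range} amounts to eight linear inequalities. Three of them always hold. The others are
\[
\frac2q>\frac12,\qquad\frac2q+\frac1p>1,\qquad\frac1p<\frac32,\qquad\frac1{p_i}<\frac12+\frac1q\quad(i=1,2).\qed
\]

\subsection{Examples}
Let $\phi$ be smooth with $\one_{[-1/20,1/20]}\le\phi\le\one_{[-1/10,1/10]}$. We write $e_n$ and $e_{n,n'}$ for unit vectors in sequence spaces, and $N$ is a large integer.

\begin{exa}[the condition on the spaces]\label{x:q}
Suppose $\sum1/q_j<1$. Choose $v_j=2$ if $q_j=2$, and $q_j'<v_j<2$ otherwise, so that $\sum1/v_j\ge2$. The space $\X_j=\ell^{v_j}(\Z)$ is $q_j$-intermediate $\UMD$. By Young's convolution inequality,
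\[
\Pi(a,b,c)=\sum_{n,n'}\sgn(n'-n)\,a_nb_{n'}c_{n+n'}
\]
has norm at most one. Let $f_1=f_2=\sum_{n=1}^N\phi(\cdot-n)e_n$, so that $\|f_j\|_{p_j}\sim N^{1/p_j}$. If $l\in[N/2,N]$ is an integer and $|x-l/2|\le1/40$, then
\[
\big\langle\BHT_1(f_1,f_2)(x),e_l\big\rangle=\sum_{\substack{1\le n,n'\le N\\n+n'=l,\ n\ne n'}}\int\phi(x-t-n)\phi(x+t-n')\frac{\mathrm dt}{|t|}\gtrsim\log N.
\]
So $\|\BHT_1(f_1,f_2)\|_p\gtrsim N^{1/p}\log N$, and \eqref{e:main} fails for all exponents.
\end{exa}

\begin{exa}[the exponent $2/3$]\label{x:p}
This is a version of Lacey's example \cite{La}. For signs $\epsilon_n$, the symbol $m=\sum_{n=1}^N\epsilon_n\one_{[n,n+1)^2}$ is the difference of the two monotone symbols
\[
\one_{\{\lfloor\xi_1\rfloor<\lfloor\xi_2\rfloor\}}+\sum_{n:\,\epsilon_n=\pm1}\one_{[n,n+1)^2}.
\]
Let $g\ne0$ be a scalar Schwartz function with spectrum in $(0,1)$, and let $f_1=f_2=g\sum_{n=1}^N\e^{2\pi in\cdot}$. Then $\|f_j\|_{p_j}\lesssim N^{1/p_j'}$ and $T_m(f_1,f_2)=g^2\sum\epsilon_n\e^{4\pi in\cdot}$. By Khintchine's inequality, the latter has $L^p$ norm $\gtrsim N^{1/2}$ for some choice of signs. A bound uniform over monotone symbols therefore requires $p\ge2/3$.
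\end{exa}

\begin{exa}[the triangular Hilbert transform]\label{x:tri}
By the Cauchy--Schwarz inequality, the form
\[
\Pi(a,b,c)=\sum_{l,n,n'}\sgn(l+n+n')\,a_{l,n}b_{n,n'}c_{n',l}
\]
has norm at most one on $\ell^2(\Z^2)^3$. For $F(x,y)=\sum_{|l|,|n|\le N}\phi(x-l)\phi(y-n)e_{l,n}$ we have $\|F\|_{L^p(\R^2;\ell^2)}\sim N^{2/p}$, whereas
\[
\iiint\Pi\big(F(x,y),F(y,z),F(z,x)\big)\frac{\mathrm dx\dd y\dd z}{x+y+z}\gtrsim N^2\log N,
\]
the integrand being nonnegative. So the triangular Hilbert form is unbounded on this triple of Hilbert spaces for all H\"older exponents. By Theorem \ref{t:main}, the bilinear Hilbert transforms are uniformly bounded on the same triple.
\end{exa}

\end{document}
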